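\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=2.4cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand\R{\mathbb{R}}
\newcommand\C{\mathbb{C}}
\newcommand\E{\mathbb{E}}
\newcommand\cR{\mathcal{R}}
\newcommand\Rl{\mathcal{R}_{\rm loc}}
\newcommand\cE{\mathcal{E}}
\newcommand\cO{\mathcal{O}}
\newcommand\cJ{\mathcal{J}}
\newcommand\eps{\varepsilon}
\newcommand\vp{\varphi}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title{Reachable states of the heat equation in several dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 93B03, 35K05; Secondary 93B07, 32U05, 35R11}
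\keywords{reachable space, caloric measure, Hunt's formula, plurisubharmonic function, observability}

\begin{abstract}
The states reachable by boundary control of the heat equation in a bounded domain $D$ extend holomorphically to an explicit set $\cE(D)\subset\C^d$. For intervals and balls it is known that, conversely, every function holomorphic near $\overline{\cE(D)}$ is reachable. We prove that this converse fails for every other domain. For convex domains we describe the reachable states by a plurisubharmonic extremal function, which also gives the best exponent in the weighted boundary observability inequality. The proofs rest on Hunt's formula and off-diagonal estimates of the free kernel. The same tools show that the half-heat equation is not null controllable in any dimension.
\end{abstract}
\maketitle

\section{Introduction}
Let $d\geq2$ and $T>0$, and let $D\subset\R^d$ be a bounded connected open set. We write $\delta_D(x)=\dist(x,D^c)$, $r_D=\max\delta_D$ and $B_r=B(0,r)$. This paper asks which functions occur as the final state $u(T,\cdot)$ in the problem
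\begin{equation}\label{eq:HE}
\begin{cases}
\partial_tu(t,x)=\Delta u(t,x),& t\in(0,T),\ x\in D,\\
u(t,x)=g(t,x),& t\in(0,T),\ x\in\partial D,\\
u(0,x)=0,& x\in D.
\end{cases}
\end{equation}
We use a narrow and a wide notion of reachability. Let $X_t$ be the Brownian motion with generator $\Delta$, and let $\tau_D$ be its first exit time from $D$.

\begin{definition}
We write $f\in\cR(D)$ if $f=u_g(T,\cdot)$ for a bounded Borel function $g$, where
\[
u_g(t,x)=\E^x[g(t-\tau_D,X_{\tau_D});\,\tau_D<t].
\]
We write $f\in\Rl(D)$ if $f=u(T,\cdot)$ for a smooth solution $u$ of the heat equation in $I\times D$, where $I$ is an open interval containing $T$. In this case no initial, boundary or growth condition is imposed.
\end{definition}

Distributional solutions, and bounded functions with the mean value property, are smooth solutions, see \cite{Doob}. Extending the control by zero past $T$, we see that $\Rl(D)$ contains $\cR(D)$, as well as the states reachable with $L^2$ or distributional controls whenever these make sense. Our positive results concern $\cR(D)$ and our negative results concern $\Rl(D)$, so both apply to all the usual classes of controls.

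The problem goes back to Fattorini and Russell \cite{FR}. On an interval it is solved. Martin, Rosier and Rouchon \cite{MRR} showed that reachable states are holomorphic in the square having the interval as a diagonal. Dard\'e and Ervedoza \cite{DE1} proved that all functions holomorphic near the closed square are reachable. Hartmann and Orsoni \cite{HO}, following \cite{HKT}, identified the reachable space for $L^2$ controls with the Bergman space of the square. In higher dimensions, Strohmaier and Waters \cite{SW} proved for Lipschitz $D$ that reachable states extend holomorphically to
\[
\cE(D)=\{x+iy:\ x\in D,\ |y|<\delta_D(x)\},
\]
and that this set cannot be enlarged. When $D$ is a ball they also proved the converse for functions holomorphic near $\overline{\cE(D)}$. Lower order terms in the ball were treated in \cite{ETS}. To our knowledge, the converse has remained open for all other domains. Our first result settles the question. For compact $L\subset\C^d$ containing $\overline D$, let $\cO(L)$ consist of the restrictions to $D$ of functions holomorphic near $L$.

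\begin{theorem}\label{th:ball}
If $D$ is not a ball, then there are a unit vector $e$ and numbers $a\in\R$, $c>r_D$ such that
\[
x\mapsto\frac1{(x\cdot e-a)^2+c^2}
\]
does not belong to $\Rl(D)$. Consequently, each of the inclusions $\cO(\overline{\cE(D)})\subset\cR(D)$ and $\cO(\overline{\cE(D)})\subset\Rl(D)$ holds if and only if $D$ is a ball.
\end{theorem}

A different description is therefore needed, and we give one for convex sets. Throughout, $\zeta=\xi+i\eta$ with $\xi,\eta\in\R^d$, $\zeta^2=\sum_j\zeta_j^2$, and $h_K(\eta)=\sup_{x\in K}x\cdot\eta$. Let
\[
\Gamma=\{\zeta\in\C^d:\re\zeta^2\leq0\}=\{\zeta:|\xi|\leq|\eta|\}.
\]

\begin{definition}\label{def:V}
The extremal function $V_D$ is the pointwise supremum of all plurisubharmonic functions $v$ on $\C^d$ such that $v(\zeta)\leq h_D(\eta)$ on $\Gamma$ and $v(\zeta)\leq C_v(1+|\zeta|)$ on $\C^d$.
\end{definition}

\begin{theorem}\label{th:convex}
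Let $D$ be convex. For a complex Radon measure $m$ and $\eps\geq0$ consider the representation
\begin{equation}\label{eq:rep}
f(x)=\int_{\C^d}e^{-ix\cdot\zeta}\,m(d\zeta),\quad x\in D,\qquad \int_{\C^d}e^{V_D(\zeta)+\eps|\zeta|}\,|m|(d\zeta)<\infty.
\end{equation}
\begin{enumerate}
\item If \eqref{eq:rep} holds with $\eps=0$, then $f\in\cR(D)$.
\item A function $f$ has a representation \eqref{eq:rep} with some $\eps>0$ if and only if it extends to an element of $\Rl(D')$ for some domain $D'\supset\overline D$.
\item Let $L\subset\C^d$ be compact and convex, $\overline D\subset L$, and $H_L(\zeta)=\max_{z\in L}\im(z\cdot\zeta)$. Then
\[
\cO(L)\subset\cR(D)\iff\cO(L)\subset\Rl(D)\iff V_D\leq H_L.
\]
\end{enumerate}
\end{theorem}

This description has the same precision as those in \cite{DE1,SW}: it is exact up to an arbitrarily small enlargement of $D$. We do not obtain a norm equivalence like the one in \cite{HO}.

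The extremal function also answers a question on observability. Let $D$ be convex or $C^2$, and let $P_t^D$ be the Dirichlet heat semigroup. We denote by $\gamma(D)$ the infimum of all $\gamma>0$ for which there is $C$ with
\begin{equation}\label{eq:obs}
\int_0^\infty e^{-\gamma/t}\|P_t^D\vp\|_2^2\,dt\leq CN(\vp)^2,\qquad N(\vp)^2:=\int_0^\infty\!\!\int_{\partial D}|\partial_nP_t^D\vp|^2\,dS\,dt,
\end{equation}
for all $\vp\in C_c^\infty(D)$. Gaussians with complex centers, as in \cite{FZ}, give $\gamma(D)\geq r_D^2/2$. Ervedoza and Zuazua \cite{EZ} proved that $\gamma(D)\leq S^2/2$ if the wave equation is observable in time $2S$. The two bounds agree for intervals and balls and leave a gap in general.

\begin{theorem}\label{th:obs}
Let $D$ be convex or $C^2$.
\begin{enumerate}
\item If $D$ is not a ball, then $\gamma(D)>r_D^2/2$.
\item If $D$ is convex, then $\gamma(D)=\kappa_D^2/2$, where $\kappa_D=\max\{V_D(\xi):\xi\in\R^d,\ |\xi|=1\}$.
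\item If $D$ is convex and lies in a slab of width $2b$, then $\gamma(D)\leq b^2$. Equality holds if $D$ also contains two balls of radius $b$ with centers at distance $\sqrt2\,b$.
\end{enumerate}
\end{theorem}

For example, $\gamma(D)=r_D^2$ for every box whose longest side is at least twice the shortest. Laurent and L\'eautaud \cite{LL} used localized eigenfunctions to show that, on manifolds, such exponents are not governed by the distance to the observation set. That mechanism is absent here, because by Rellich's identity the eigenfunctions are uniformly observable from $\partial D$. The factor $2$ is closer to the one found by Lissy \cite{Li1} for fast controls on an interval.

Our method shares the use of Hunt's formula with the work of Rutkowski \cite{Ru} on the equivalence of the mean value, distributional and classical notions of fractional caloric functions. In \cite[Section~3]{Ru}, interior regularity is obtained by differentiating Hunt's formula. The derivatives then fall on the free kernel away from its pole, where they are bounded uniformly in time. We ask which operators $F(-i\nabla)$ of \emph{infinite} order keep this off-diagonal bound. A growth condition on $\Gamma$ is sufficient, and Hunt's formula tested on exponentials gives the converse estimate. Some of these operators are not carried by $\overline{\cE(D)}$, which is the reason for Theorem~\ref{th:ball}. Representations like \eqref{eq:rep} are in the spirit of Ehrenpreis \cite{Eh}, and the Phragm\'en--Lindel\"of principle was applied to observability on an interval in \cite{DE2}.

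In the fractional setting of \cite{Ru}, the same device applied in the time variable gives the following result. Here $\Delta^{1/2}=-(-\Delta)^{1/2}$.

\begin{theorem}\label{th:half}
Let $\Omega$ be $\R^d$, the torus $\R^d/\mathbb Z^d$, or a bounded open subset of $\R^d$ with the zero exterior condition. If a Borel set $\omega\subset\Omega$ is not dense in $\Omega$, then there is $u_0\in L^2(\Omega)$ such that for no $T>0$ and $g\in L^2((0,T)\times\omega)$ does the solution of $\partial_tu=\Delta^{1/2}u+g\mathbf 1_\omega$, $u(0)=u_0$, vanish at time $T$.
\end{theorem}

This was proved for the circle by Koenig \cite{Ko1} and for the line by Lissy \cite{Li2}, see also \cite{HK}. Koenig \cite{Ko2} treated orders below one and conjectured the result for order one beyond the circle.

Section~\ref{sec:prelim} collects facts on the caloric measure and on $V_D$, and Section~\ref{sec:est} contains the off-diagonal estimates. The four theorems are proved, in the order stated, in Sections~\ref{sec:ball}--\ref{sec:half}.

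\section{Preliminaries}\label{sec:prelim}
Functions are complex valued, and $\widehat\vp(\zeta)=\int\vp(x)e^{-ix\cdot\zeta}dx$. Let $p_t(x)=(4\pi t)^{-d/2}e^{-|x|^2/4t}$, $P_t\phi=p_t*\phi$ and $P_t^D\phi(x)=\E^x[\phi(X_t);\,\tau_D>t]$. For bounded Borel $\phi$, the strong Markov property gives Hunt's formula
\begin{equation}\label{eq:Hunt}
P_t^D\phi(x)=P_t\phi(x)-\E^x[P_{t-\tau_D}\phi(X_{\tau_D});\,\tau_D\leq t],\quad x\in D.
\end{equation}
For $\vp\in L^1(D)$ we define a measure on $(0,\infty)\times\partial D$ by
\[
\cJ\vp(A)=\int_D\vp(x)\,\mathbb P^x\big((\tau_D,X_{\tau_D})\in A\big)\,dx.
\]
It plays the role of the lateral Poisson kernel of \cite{Ru}. We write $\|\cJ\vp\|$ for its total variation, and $\|\cJ\vp\|_T$ for its variation on $(0,T)\times\partial D$. By \eqref{eq:Hunt} and the symmetry of $P_t^D$,
\begin{equation}\label{eq:MV}
\int_D u(t,x)\vp(x)\,dx=\int_Du(0,x)P_t^D\vp(x)\,dx+\int_{(0,t]\times\partial D}u(t-s,y)\,\cJ\vp(ds,dy)
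\end{equation}
holds for $u(s,\cdot)=P_s\phi$. By It\^o's formula it also holds for every smooth solution $u$ on $\R\times\R^d$. The choice $u(s,x)=e^{-s\zeta^2-ix\cdot\zeta}$ yields
\begin{equation}\label{eq:HF}
\widehat\vp(\zeta)=e^{t\zeta^2}\widehat{P_t^D\vp}(\zeta)+\int_{(0,t]\times\partial D}e^{s\zeta^2-iy\cdot\zeta}\,\cJ\vp(ds,dy),\quad\zeta\in\C^d.
\end{equation}

\begin{lemma}\label{lem:dual}
There is $C=C(D,T)$ such that
\begin{equation}\label{eq:key}
|\widehat\vp(\zeta)|\leq e^{V_D(\zeta)}\|\cJ\vp\|\quad\text{and}\quad\|\cJ\vp\|\leq C\|\cJ\vp\|_T,\qquad\vp\in C_c^\infty(D),\ \zeta\in\C^d.
\end{equation}
Moreover, if $f\in C(D)$ and $|\int f\vp|\leq C_f\|\cJ\vp\|$ for all $\vp\in C_c^\infty(D)$, then $f\in\cR(D)$.
\end{lemma}
\begin{proof}
For $\zeta\in\Gamma$ we let $t\to\infty$ in \eqref{eq:HF} and get $|\widehat\vp(\zeta)|\leq e^{h_D(\eta)}\|\cJ\vp\|$. Thus $\log(|\widehat\vp|/M)$ competes in Definition~\ref{def:V} for every $M>\|\cJ\vp\|$. This is the first inequality.

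For the second we follow Jones \cite{Jo}. Let $t=T/2$. Take a Gevrey function $\theta$ of order $3/2$ with $\theta(s)=0$ for $s\leq t/4$ and $\theta(s)=(4\pi s)^{-1/2}$ for $s\geq t/2$. Then
\[
q_s(x)=\prod_{j=1}^d\sum_{k=0}^\infty\theta^{(k)}(s)\frac{x_j^{2k}}{(2k)!}
\]
is a smooth solution on $\R\times\R^d$, with $q_0=0$ and $q_t=p_t$. If $|\phi|\leq\mathbf 1_D$, then $u(s,\cdot)=P_s\phi-q_s*\phi$ vanishes at $s=t$ and is bounded on $[0,t]\times\overline D$ independently of $\phi$. Hence \eqref{eq:MV} gives $\|P_t^D\vp\|_1\leq C\|\cJ\vp\|_T$. By the Markov property, the part of $\cJ\vp$ on $(t,\infty)\times\partial D$ is a translate of $\cJ P_t^D\vp$, so its variation is at most $\|P_t^D\vp\|_1$. This proves \eqref{eq:key}.

Finally, all the measures $\cJ\vp$ are absolutely continuous with respect to the finite measure $\cJ\mathbf 1_D$. By the Hahn--Banach theorem in $L^1((0,T)\times\partial D,\cJ\mathbf 1_D)$, there is a bounded Borel $g$ such that
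\[
\int f\vp=\int_{(0,T)\times\partial D}g(T-s,y)\,\cJ\vp(ds,dy)=\int u_g(T,\cdot)\,\vp,\qquad\vp\in C_c^\infty(D).
\]
Both $f$ and $u_g(T,\cdot)$ are continuous, so they coincide.
\end{proof}

\begin{lemma}\label{lem:V}
The function $V_D$ is plurisubharmonic, positively homogeneous of degree one, and equal to $h_D(\eta)$ on $\Gamma$. If $D\subset B_R$, then
\begin{equation}\label{eq:Vball}
h_D(\eta)\leq V_D(\zeta)\leq R\max(|\xi|,|\eta|),\quad\zeta\in\C^d.
\end{equation}
If $D$ lies in a slab of width $2b$, then $V_D(\xi)\leq\sqrt2\,b|\xi|$ for $\xi\in\R^d$.
\end{lemma}
\begin{proof}
The convex function $h_D(\eta)$ is a competitor, which gives the lower bound. The upper bound is clear on $\Gamma$. Let $v$ be a competitor and let $\zeta\notin\Gamma$. Put $e=\xi/|\xi|$ and $\eta^\perp=\eta-(\eta\cdot e)e$. The function $v(ze+i\eta^\perp)-R\re z$ is subharmonic in $U=\{\re z>0,\ \re z^2>|\eta^\perp|^2\}$, grows at most linearly, and is nonpositive on $\partial U$. Since $U\subset\{|\arg z|<\pi/4\}$, it is nonpositive in $U$ by the Phragm\'en--Lindel\"of principle. At $z=|\xi|+i\eta\cdot e$ this gives \eqref{eq:Vball}.

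The upper semicontinuous regularization $V_D^*$ is therefore plurisubharmonic, and $V_D^*\leq h_D(\eta)$ in the interior of $\Gamma$. Each point of $\partial\Gamma$ is an endpoint of an open segment lying in that interior. A segment in a complex line is not thin at its endpoints \cite[Theorem~3.8.3]{Ra}, so the inequality holds on all of $\Gamma$. Thus $V_D^*$ is a competitor and $V_D=V_D^*$. Homogeneity holds because the class of competitors is invariant under $v\mapsto v(\lambda\,\cdot)/\lambda$.

A translation of $D$ by $x_0$ adds $x_0\cdot\eta$ to $V_D$. For the last claim we may therefore assume $D\subset\{|x_d|<b\}$. Fix $\xi'\in\R^{d-1}$, and let $U=\{\re z^2>-|\xi'|^2\}$ and $W=z^2+2|\xi'|^2$. Then $\re W>0$ in $U$. On $\partial U$ we have $(\xi',z)\in\Gamma$ and $W=-\bar z^2$, so
\[
V_D(\xi',z)\leq b|\im z|=b\re\sqrt W.
\]
We apply the maximum principle in $U$ to $V_D(\xi',z)-b\re\sqrt W-\eps\re W^{3/4}$, which tends to $-\infty$ at infinity, and let $\eps\to0$. This gives $V_D(\xi)\leq b(\xi_d^2+2|\xi'|^2)^{1/2}$.
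\end{proof}

The indicator $\iota_F$ of an entire function $F$ of exponential type is the upper semicontinuous regularization of $\limsup_{s\to\infty}s^{-1}\log|F(s\zeta)|$. For Theorem~\ref{th:convex}(3) and Theorem~\ref{th:obs}(2) we need two classical results.
\begin{itemize}
\item[(KM)] (Kiselman, Martineau; see \cite{Ki} and \cite[Chapter~7]{LG}.) Every plurisubharmonic function on $\C^d$ which is positively homogeneous of degree one is the indicator of an entire function of exponential type.
\item[(EM)] (Ehrenpreis, Martineau; see \cite[Theorem~4.5.3]{Ho}.) Let $L\subset\C^d$ be compact and convex, and let $F$ be entire with $|F|\leq Ce^{H_L}$. Then there is a linear functional $\mu_F$ on the entire functions such that $\mu_F(e^{-iz\cdot\zeta})=F(\zeta)$, and $|\mu_F(\psi)|\leq C_U\sup_U|\psi|$ for every neighborhood $U$ of $L$.
\end{itemize}

\section{Off-diagonal estimates for operators of infinite order}\label{sec:est}
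\begin{definition}
Let $K\subset\R^d$ be compact and convex. An entire function $F$ of exponential type is \emph{$K$-admissible} if $|F(\zeta)|\leq Ce^{h_K(\eta)}$ on $\Gamma$. It is \emph{admissible in $D$} if this holds for some $K\subset D$.
\end{definition}

Such a function may grow exponentially on $\R^d$. Nevertheless,
\[
w(t,y)=F(-i\nabla)p_t(y):=(2\pi)^{-d}\int_{\R^d}F(\xi)e^{iy\cdot\xi-t|\xi|^2}\,d\xi
\]
is a smooth solution of the heat equation for $t>0$, bounded when $t$ is bounded away from zero.

\begin{lemma}\label{lem:off}
Let $F$ be $K$-admissible and let $\eps>0$. Then
\[
|w(t,y)|+|\nabla w(t,y)|\leq C_\eps\exp\Big(-\frac{\dist(y,K)^2}{16t}\Big),\qquad t>0,\ \dist(y,K)\geq\eps.
\]
\end{lemma}
\begin{proof}
Let $\rho=\dist(y,K)$, and let $\nu=\nu(y)$ be the unit vector pointing to $y$ from the nearest point of $K$. Then $y\cdot\nu=h_K(\nu)+\rho$. For $\Lambda>0$ put $\ell=(|\xi|^2+\Lambda^2)^{1/2}$. We claim that
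\begin{equation}\label{eq:contour}
w(t,y)=(2\pi)^{-d}\int_{\R^d}F(\zeta)e^{iy\cdot\zeta-t\zeta^2}\Big(1+i\frac{\xi\cdot\nu}{\ell}\Big)d\xi,\qquad\zeta=\xi+i\ell\nu.
\end{equation}
After a rotation, $\nu=e_d$. For fixed $\xi'\in\R^{d-1}$, we move the integration in $z=\zeta_d$ from $\R$ to the upper branch of the hyperbola $\re z^2=-|\xi'|^2-\Lambda^2$. Up to a constant factor the integrand is $\Phi(z)e^{i\rho z-tz^2}$, where $\Phi(z)=F(\xi',z)e^{ih_K(\nu)z}$.

The function $\Phi$ is of exponential type and is bounded on each ray with $\pi/4<\arg z<3\pi/4$. By the continuity of the indicator in one variable \cite[Chapter~5]{Bo}, there is $\delta\in(0,\pi/12)$ such that $|\Phi(z)|\leq Ce^{\rho|z|/4}$ in the sector $|\arg z-\pi/2|\leq\pi/4+\delta$. In this sector $\im z\geq|z|/2$, and between the two contours $\re z^2$ is bounded below. In the rest of the upper half-plane $\re z^2\geq|z|^2\sin2\delta$. So the integrand decays exponentially between the contours, and Cauchy's theorem gives \eqref{eq:contour}.

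In \eqref{eq:contour} we have $\zeta\in\Gamma$ and $\re\zeta^2=-\Lambda^2$, so the integrand is bounded by $Ce^{t\Lambda^2-\rho\ell}$. The same argument applies to $\nabla w$, with an extra factor $|\zeta|\leq\sqrt2\,\ell$. Since
\[
(1+\ell)e^{-\rho\ell}\leq C_\eps e^{-\rho\ell/\sqrt2}\leq C_\eps e^{-\eps|\xi|/2-\rho\Lambda/2},
\]
the choice $\Lambda=\rho/(4t)$ completes the proof.
\end{proof}

We now transfer this bound from the free kernel to $D$.

\begin{lemma}\label{lem:sweep}
Let $F$ be admissible in $D$. There are $\vp_\sigma\in C_c^\infty(D)$, $\sigma\in(0,1)$, with the following properties.
\begin{enumerate}
\item As $\sigma\to0$, $\|\vp_\sigma-w(\sigma,\cdot)\|_{L^1(\R^d)}\to0$ and $\widehat{\vp_\sigma}\to F$ pointwise on $\C^d$.
\item $\sup_\sigma|\int f\vp_\sigma|<\infty$ for every $f\in\Rl(D)$.
\item If $D$ is convex or $C^2$, then $\sup_\sigma N(\vp_\sigma)<\infty$.
\end{enumerate}
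\end{lemma}
\begin{proof}
Take $\chi\in C_c^\infty(D)$ equal to $1$ near $K$, and let $\vp_\sigma=\chi w(\sigma,\cdot)$. By Lemma~\ref{lem:off},
\[
\int_{\R^d}|1-\chi(y)|\,|w(\sigma,y)|\,e^{M|y|}\,dy\to0\quad\text{for every }M.
\]
The Fourier transform of $w(\sigma,\cdot)$ is $F(\zeta)e^{-\sigma\zeta^2}$, so (1) follows.

Given $\delta>0$, take a smooth $\theta$ equal to $1$ on $[0,\delta/2]$ and to $0$ on $[\delta,\infty)$. Put $v_\sigma(t,y)=\theta(t)\chi(y)w(t+\sigma,y)$. Then
\[
G_\sigma:=(\partial_t-\Delta)v_\sigma=\theta'\chi w-\theta\,(2\nabla\chi\cdot\nabla w+w\Delta\chi)
\]
is supported in $[0,\delta]\times\operatorname{supp}\chi$. By Lemma~\ref{lem:off} it is bounded uniformly in $\sigma$. Let $f=u(T,\cdot)$, where $u$ is a solution in $I\times D$, and choose $\delta$ with $[T-\delta,T]\subset I$. Testing the equation for $u$ with $v_\sigma$ we get
\[
\int_Df\vp_\sigma=-\int_0^\delta\!\!\int_Du(T-t,y)\,G_\sigma(t,y)\,dy\,dt,
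\]
which proves (2).

For (3) we take $\delta=1$ and write
\[
P_t^D\vp_\sigma=v_\sigma(t,\cdot)-\int_0^tP^D_{t-s}G_\sigma(s,\cdot)\,ds.
\]
The first term vanishes near $\partial D$. For convex or $C^2$ sets the Dirichlet Laplacian has domain $H^2(D)\cap H^1_0(D)$ \cite{Gr}. By maximal $L^2$ regularity, the second term is bounded in $L^2((0,\infty),H^2(D))$ uniformly in $\sigma$. The trace theorem gives (3).
\end{proof}

\section{The holomorphic description holds only for balls}\label{sec:ball}
Our admissible functions are built from the quadratic form $Q(\zeta)=\zeta^2+\zeta_1^2$. Note that $\cosh(\beta\sqrt Q)$ is entire and of exponential type.

\begin{lemma}\label{lem:Q}
If $|\xi|\leq|\eta|=1$, then
\[
\big|\re\sqrt{Q(\zeta)}\big|\leq\min\Big\{1+\frac{|\eta_1|}{\sqrt2},\ \sqrt2\Big(1-\frac{1-\eta_1^2}{12}\Big)\Big\}.
\]
\end{lemma}
\begin{proof}
By continuity we may assume $\eta_1\neq0$. Write $\sqrt{Q(\zeta)}=A+iB$, $\xi=(\xi_1,\xi'')$ and $\eta=(\eta_1,\eta'')$. Then
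\[
A^2-B^2=Q(\xi)-Q(\eta),\qquad AB=2\xi_1\eta_1+\xi''\cdot\eta''.
\]
Let $k\in(\sqrt2,2]$ solve $k-2/k=|\eta_1|$, and put $S=3-4/k^2>0$. Substitution shows that
\[
\frac{4\eta_1^2}{k^2-2}=4-\frac8{k^2},\qquad\frac{1-\eta_1^2}{k^2-1}=\frac4{k^2}-1,\qquad k^2-Q(\eta)=S.
\]
By the Cauchy--Schwarz inequality,
\[
A^2B^2\leq\big((k^2-2)\xi_1^2+(k^2-1)|\xi''|^2\big)\Big(\frac{4\eta_1^2}{k^2-2}+\frac{1-\eta_1^2}{k^2-1}\Big)\leq(k^2-Q(\xi))S=(S+B^2-A^2)S.
\]
This says $(A^2-S)(B^2+S)\leq0$, so $A^2\leq S$. It remains to note that
\[
S=1+\frac{2|\eta_1|}k\leq\Big(1+\frac{|\eta_1|}{\sqrt2}\Big)^2\quad\text{and}\quad S=2-\frac{1-\eta_1^2}{k^2-1}\leq2\Big(1-\frac{1-\eta_1^2}6\Big).\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:F}
If $D$ is not a ball, then there are a unit vector $e$, numbers $a\in\R$ and $c>r_D$, and a function $F$ admissible in $D$ such that
\begin{equation}\label{eq:Fline}
F(ke)=e^{-iak}\cosh(ck),\quad k\in\R.
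\end{equation}
\end{lemma}
\begin{proof}
The statement is invariant under similarities, so we assume $r_D=1$ and $B_1\subset D$. Since $D$ is connected and $D\neq B_1$, some point of $\partial B_1$ lies in $D$. We assume that it is $e_1$. For $\eps\in(0,1/12)$ let $\beta=(1+2\eps)/(1-12\eps)$, and let $K$ be the convex hull of $\overline{B_1}\cup\{\beta e_1\}$. Then $h_K(\eta)=\max(|\eta|,\beta\eta_1)$. Put
\[
v(\zeta)=\eps\eta_1+(1+\eps)\big|\re\sqrt{Q(\zeta)/2}\big|.
\]
If $|\xi|\leq|\eta|=1$, then by Lemma~\ref{lem:Q},
\[
v(\zeta)\leq1+\eps+\eps\eta_1-\frac{1-\eta_1^2}{12}=1+(1+\eta_1)\Big(\eps-\frac{1-\eta_1}{12}\Big).
\]
This is at most $1$ when $\eta_1\leq1-12\eps$, and at most $1+2\eps\leq\beta\eta_1$ otherwise. By homogeneity, $v(\zeta)\leq h_K(\eta)$ on $\Gamma$.

Let $\delta=\delta_D(e_1)$. Fix $\eps$ so small that $K\subset\overline{B_1}\cup B(e_1,\delta/2)$. Then fix $\lambda<1$ with $1-\lambda<\delta/2$ and $c:=\lambda(1+\eps)>1$. We have $\lambda K\subset B_1\cup B(e_1,\delta)\subset D$. With $a=\lambda\eps$, the function
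\[
F(\zeta)=e^{-ia\zeta_1}\cosh\big(c\sqrt{Q(\zeta)/2}\big)
\]
satisfies $|F|\leq e^{\lambda v}$. So it is $\lambda K$-admissible, and \eqref{eq:Fline} holds with $e=e_1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:ball}]
Take $F,e,a,c$ from Lemma~\ref{lem:F}, and let
\begin{equation}\label{eq:f}
f(x)=\frac1{(x\cdot e-a)^2+c^2}=\frac1{2c}\int_\R e^{-c|k|}e^{-ik(x\cdot e-a)}\,dk.
\end{equation}
By Fubini's theorem and \eqref{eq:Fline},
\[
\int_{\R^d}f(x)w(\sigma,x)\,dx=\frac1{2c}\int_\R e^{-c|k|}\cosh(ck)\,e^{-\sigma k^2}dk\geq\frac1{4c}\sqrt{\frac\pi\sigma}.
\]
Since $f$ is bounded, Lemma~\ref{lem:sweep}(1) shows that $|\int f\vp_\sigma|\to\infty$. By Lemma~\ref{lem:sweep}(2), $f\notin\Rl(D)$. On the other hand, $f$ is holomorphic in $\{|\im z|<c\}$, and this set contains $\overline{\cE(D)}$.

The case of the ball is due to \cite{SW}. For our class of controls it follows from Theorem~\ref{th:convex}(3), proved independently below, and \eqref{eq:Vball}. Indeed, $L=\overline{\cE(B_R)}=\{x+iy:|x|+|y|\leq R\}$ is convex and $H_L(\zeta)=R\max(|\xi|,|\eta|)$.
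\end{proof}

\section{Reachable states in convex sets are integrals of exponentials}\label{sec:convex}
In this section $D$ is convex and, after a translation, $0\in D$. We first show that $V_D$ is almost attained by admissible functions.

\begin{lemma}\label{lem:KM}
For every $\lambda\in(0,1)$ there is a function $F$ admissible in $D$ with $\iota_F=\lambda V_D$.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:V} and (KM), there is an entire $F$ of exponential type with $\iota_F=\lambda V_D$. The plurisubharmonic functions $s^{-1}\log|F(s\zeta)|$, $s\geq1$, are locally uniformly bounded above. Their regularized upper limit equals the continuous function $\lambda h_D(\eta)$ on the compact set $\{|\xi|\leq|\eta|=1\}$. By Hartogs' lemma, $|F(\zeta)|\leq C_\eps\exp(\lambda h_D(\eta)+\eps|\eta|)$ on $\Gamma$ for every $\eps>0$. For small $\eps$ the set $K=\lambda\overline D+\overline{B_\eps}$ lies in $D$.
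\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:convex}]
(1) Since $V_D(\zeta)\geq h_D(\eta)$, the function $f$ is continuous on $D$. By \eqref{eq:key},
\[
\Big|\int f\vp\Big|=\Big|\int\widehat\vp\,dm\Big|\leq\|\cJ\vp\|\int e^{V_D}d|m|,\quad\vp\in C_c^\infty(D).
\]
Lemma~\ref{lem:dual} gives $f\in\cR(D)$.

(2) Assume \eqref{eq:rep} with $\eps>0$. For $\lambda>1$ close to $1$, we have $V_{\lambda D}=\lambda V_D\leq V_D+\eps|\zeta|$ by \eqref{eq:Vball}. By (1), the integral in \eqref{eq:rep} defines an element of $\cR(\lambda D)$.

Conversely, let $f=u(T,\cdot)$, where $u$ is a solution near $[T-\delta,T]\times D'$. Choose $\eps>0$ with $K=\overline D+\overline{B_{2\eps}}\subset D'$, and $\chi\in C_c^\infty(D')$ equal to $1$ near $K$. The function $G=(\partial_t-\Delta)(\chi u)$ is bounded on $[T-\delta,T]\times\R^d$. Its spatial support is compact and lies at some distance $\rho>0$ from $K$. By Duhamel's formula,
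\[
f(x)=P_\delta[\chi u(T-\delta,\cdot)](x)+\int_0^\delta\!\!\int p_t(y-x)\,G(T-t,y)\,dy\,dt,\quad x\in D.
\]
By Fourier inversion, the first term has the form \eqref{eq:rep}, with a measure on $\R^d$ of Gaussian decay.

In the second term we express $p_t(y-x)$ by \eqref{eq:contour}, with $\Lambda=1$ and the $K$-admissible function $F(\zeta)=e^{-ix\cdot\zeta}$. The contour $\zeta=\xi+i\ell\nu(y)$ lies in $\Gamma$ and does not depend on $x$. So this term equals $\int e^{-ix\cdot\zeta}m(d\zeta)$, where $m$ is the image of
\[
(2\pi)^{-d}\,G(T-t,y)\,e^{iy\cdot\zeta-t\zeta^2}\big(1+i\xi\cdot\nu(y)/\ell\big)\,d\xi\,dy\,dt
\]
under $(\xi,y,t)\mapsto\zeta$. On the contour, $V_D(\zeta)+\eps|\zeta|\leq h_K(\eta)$ and $|e^{iy\cdot\zeta-t\zeta^2}|e^{h_K(\eta)}\leq e^{t-\rho|\xi|}$. This gives the required integrability.

(3) Assume $V_D\leq H_L$, and let $f\in\cO(L)$. Since $L$ is convex, $f$ is a uniform limit of polynomials $\psi_n$ on a neighborhood of $L$. Let $Y$ be the Banach space of entire functions with $\|F\|_Y=\sup|F|e^{-H_L}<\infty$. The functionals $F\mapsto\mu_F(\psi_n)=\psi_n(i\nabla)F(0)$ are continuous on $Y$, and by (EM) they converge for each $F\in Y$. By the Banach--Steinhaus theorem, $|\mu_F(\psi_n)|\leq C\|F\|_Y$ for all $n$. We take $F=\widehat\vp$, so that $\mu_F(\psi_n)=\int\psi_n\vp$. Letting $n\to\infty$ and using \eqref{eq:key}, we get $|\int f\vp|\leq C\|\cJ\vp\|$. By Lemma~\ref{lem:dual}, $f\in\cR(D)\subset\Rl(D)$.

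Now assume $\cO(L)\subset\Rl(D)$. Take $F$ from Lemma~\ref{lem:KM} and $\vp_\sigma$ from Lemma~\ref{lem:sweep}. Consider the Banach space of bounded holomorphic functions on the open $\delta$-neighborhood of $L$. By Lemma~\ref{lem:sweep}(2), the functionals $f\mapsto\int f\vp_\sigma$ are pointwise bounded on this space, hence uniformly bounded. Evaluating them at $e^{-iz\cdot\zeta}$ and letting $\sigma\to0$, we obtain
\[
|F(\zeta)|\leq C_\delta e^{H_L(\zeta)+\delta|\zeta|}.
\]
As $H_L$ is continuous and $\delta>0$ is arbitrary, $\lambda V_D=\iota_F\leq H_L$. We conclude by letting $\lambda\to1$.
\end{proof}

\begin{remark}
Let $D=(-2,2)\times(-1,1)$ and $f(x)=(x_1^2+c^2)^{-1}$, $c>0$. Then $f\in\cO(\overline{\cE(D)})$ as soon as $c>1$, but the threshold for reachability is $\sqrt2$. If $c>\sqrt2$, then $f\in\cR(D)$ by \eqref{eq:f}, Lemma~\ref{lem:V} and Theorem~\ref{th:convex}(1). If $c<\sqrt2$, then $\cosh(c\sqrt{Q/2})$ is admissible in $D$ by the first bound in Lemma~\ref{lem:Q}, and the proof of Theorem~\ref{th:ball} shows that $f\notin\Rl(D)$.
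\end{remark}

\section{The extremal function gives the sharp observability exponent}\label{sec:obs}
Let $D$ be convex or $C^2$, and let $D\subset B_R$. For $\vp\in C_c^\infty(D)$ and $\psi\in C_c^\infty(\R\times\R^d)$, the formulas of Dynkin and Green give
\[
\int\psi\,d\cJ\vp=\int_D\psi(0,\cdot)\vp+\int_0^\infty\!\!\int_DP_t^D\vp\,(\partial_t+\Delta)\psi=-\int_0^\infty\!\!\int_{\partial D}\psi\,\partial_nP_t^D\vp\,dS\,dt.
\]
Thus $\cJ\vp=-\partial_nP_t^D\vp\,dS\,dt$. By \eqref{eq:key} and the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:JN}
\|\cJ\vp\|\leq CN(\vp).
\end{equation}

\begin{lemma}\label{lem:lower}
If $F$ is admissible in $D$ and $\gamma'>\gamma(D)$, then $|F(\zeta)|\leq C\exp(\sqrt{2\gamma'}\,|\xi|+R|\eta|)$ on $\C^d$.
\end{lemma}
\begin{proof}
Take $\gamma<\gamma'$ for which \eqref{eq:obs} holds, and $\theta\in(\gamma/\gamma',1)$. The norm $\|P_t^D\vp\|_2$ is nonincreasing in $t$. Restricting the integral in \eqref{eq:obs} to $(\theta t,t)$, we get
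\[
\|P_t^D\vp\|_2^2\leq Ct^{-1}e^{\gamma/(\theta t)}N(\vp)^2\leq Ce^{\gamma'/t}N(\vp)^2,\quad t>0.
\]
By \eqref{eq:HF} and \eqref{eq:JN},
\[
|\widehat\vp(\zeta)|\leq C\exp\Big(t|\xi|^2+\frac{\gamma'}{2t}+R|\eta|\Big)N(\vp).
\]
We take the infimum over $t>0$, put $\vp=\vp_\sigma$, and apply parts (1) and (3) of Lemma~\ref{lem:sweep}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:obs}]
(1) Lemma~\ref{lem:lower}, applied to the function from Lemma~\ref{lem:F}, gives $r_D<c\leq\sqrt{2\gamma(D)}$.

(2) Applied to the functions from Lemma~\ref{lem:KM}, it gives $\lambda V_D(\xi)\leq\sqrt{2\gamma(D)}\,|\xi|$ for real $\xi$ and all $\lambda<1$. Hence $\gamma(D)\geq\kappa_D^2/2$.

For the reverse inequality let $\beta>\kappa_D$. By \eqref{eq:key} and the bound $\beta|\xi|-t|\xi|^2\leq\beta^2/(4t)$,
\[
\|P_t\vp\|_\infty\leq\|\cJ\vp\|\int_{\R^d}e^{\kappa_D|\xi|-t|\xi|^2}d\xi\leq Ce^{\beta^2/(4t)}\|\cJ\vp\|.
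\]
Hunt's formula in the form \eqref{eq:MV}, with $|\phi|\leq\mathbf 1_D$, gives $\|P_t^D\vp\|_1\leq|D|\,\|P_t\vp\|_\infty+\|\cJ\vp\|$. The norm of $P_s^D\colon L^1\to L^2$ is at most $Cs^{-d/4}$. Together with \eqref{eq:JN} this yields, for each $\theta\in(0,1)$,
\[
\|P_t^D\vp\|_2^2\leq Ct^{-d/2}\|P^D_{\theta t}\vp\|_1^2\leq Ct^{-d/2}e^{\beta^2/(2\theta t)}N(\vp)^2.
\]
We use this for $t\leq1$, and the exponential decay of $P_t^D$ in $L^2$ for $t>1$. It follows that \eqref{eq:obs} holds for all $\gamma>\beta^2/(2\theta)$. Hence $\gamma(D)\leq\kappa_D^2/2$.

(3) Lemma~\ref{lem:V} gives $\kappa_D\leq\sqrt2\,b$. Suppose that $D$ contains the two balls, and place their centers at $\pm be_1/\sqrt2$. Then $h_D(\eta)\geq b(|\eta|+|\eta_1|/\sqrt2)$. The function $|\re\sqrt z|$ is subharmonic in $\C$, so $b|\re\sqrt Q|$ is plurisubharmonic. By Lemma~\ref{lem:Q} it competes in Definition~\ref{def:V}. Thus $V_D(e_1)\geq\sqrt2\,b$, and both claims follow from (2).
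\end{proof}

\section{The half-heat equation is not null controllable}\label{sec:half}
In this section $X_t$, $P_t$ and $P_t^\Omega$ refer to the Cauchy process, and $p_t^\Omega$ is the kernel of $P_t^\Omega$. The free kernel is
\[
p_t(y)=c_d\,t\,(t^2+|y|^2)^{-(d+1)/2}.
\]
Formula \eqref{eq:Hunt} remains valid. The off-diagonal estimate now reads as follows: for $|y|\geq r$, the function $t\mapsto p_t(y)$ extends holomorphically to the strip $|\im t|<r/2$, and
\begin{equation}\label{eq:Cauchy}
|p_t(y)|\leq C|t|\,|y|^{-d-1}\quad\text{there}.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{th:half}]
We may assume that $B_r\subset\Omega\setminus\omega$ for some $r\in(0,1/2)$. Let $u_0=p_1^\Omega(0,\cdot)$ and $S=T+1$. Suppose that
\begin{equation}\label{eq:null}
P_T^\Omega u_0+\int_0^TP^\Omega_{T-s}[g(s,\cdot)\mathbf 1_\omega]\,ds=0.
\end{equation}
We claim that there is a measure $\mu$ on $[0,S]\times B_r^c$ with $\int|y|^{-d-1}\,d|\mu|<\infty$ such that
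\begin{equation}\label{eq:swept}
p_{S+\sigma}(0)=\int p_{s+\sigma}(y)\,\mu(ds,dy),\quad\sigma>0.
\end{equation}
Let $\Omega$ be bounded. Integrating \eqref{eq:null} against $p_\sigma$ gives
\[
P_S^\Omega p_\sigma(0)+\int_0^T\!\!\int_\omega g(s,y)\,P^\Omega_{T-s}p_\sigma(y)\,dy\,ds=0.
\]
By \eqref{eq:Hunt},
\[
P_t^\Omega p_\sigma(y)=p_{t+\sigma}(y)-\E^y[p_{t-\tau_\Omega+\sigma}(X_{\tau_\Omega});\,\tau_\Omega\leq t].
\]
Since $\omega\cup\Omega^c\subset B_r^c$, we obtain \eqref{eq:swept} with a finite measure $\mu$.

For $\Omega=\R^d$ the expectations are absent, and $\mu(ds,dy)=-g(T-s,y)\,ds\,dy$ on $(0,T)\times\omega$. For the torus we lift \eqref{eq:null} to $\R^d$. Then $\mu$ is given by the same expression with periodic $g$, minus the unit masses at the points $(S,k)$, $k\in\mathbb Z^d\setminus\{0\}$. In both cases $\int|y|^{-d-1}d|\mu|<\infty$, so the claim holds.

By \eqref{eq:Cauchy}, the right-hand side of \eqref{eq:swept} extends holomorphically to $|\im\sigma|<r/2$. The left-hand side equals $c_d(S+\sigma)^{-d}$ and has a pole at $\sigma=-S$. This is a contradiction.
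\end{proof}

\end{document}
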